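\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Def}{Definition}

\newcommand\F{\mathbb{F}_2}
\newcommand\Rlin{\mathsf{R}^{\mathrm{lin}}}
\newcommand\Rone{\mathsf{R}^{\rightarrow}}
\newcommand\Rsim{\mathsf{R}^{\parallel}}
\newcommand\Rthree{\mathsf{R}^{\rightarrow}_{3}}
\newcommand\alice{\textsf{Alice}}
\newcommand\bob{\textsf{Bob}}
\newcommand\av{\mathbf{E}}

\begin{document}
\title{\bf Constant derivatives, XOR functions, and the linear sketching conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the randomized one-way communication complexity $\Rone(f\circ\oplus)$ of an XOR function $f(x\oplus y)$ with the dimension $\Rlin(f)$ of the smallest randomized $\F$-linear sketch for $f$. Kannan, Mossel, Sanyal and Yaroslavtsev conjectured that the two agree up to polylogarithmic factors for every Boolean function. We disprove this conjecture. For every $\epsilon>0$ we give explicit total functions $f:\F^n\to\F$ of the following two kinds.
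\begin{enumerate}
\item $\Rone(f\circ\oplus)=O(\log n)$ and $\Rlin(f)\ge n^{1/2-\epsilon}$. Since $\Rlin(f)=O(2^{\Rone(f\circ\oplus)})$ always holds, this gap is the largest possible, up to the constant in the exponent.
\item $\Rone(f\circ\oplus)=\log^{O(1)}n$ and $\Rlin(f)\ge n^{1-\epsilon}$.
\end{enumerate}
Both upper bounds hold for simultaneous messages and with one-sided error. Our functions ask whether a derivative of a polynomial of small polynomial rank is the constant $1$. Polynomial rank also appears in the degree-reduction method of Tsang, Wong, Xie and Zhang, which uses rounds of parity queries where we use one round of nonlinear messages. The lower bounds follow from an identity for quadratic forms on odd cycles and a dimension count. The phenomenon is specific to two players: with three, one-way protocols and linear sketches are polynomially equivalent.
\end{abstract}

\section{Introduction}

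\paragraph{XOR functions and parity queries.}
A Boolean function $f:\F^n\to\F$ defines a communication problem $f\circ\oplus$, in which \alice{} holds $x$, \bob{} holds $y$, and the goal is to compute $f(x+y)$. Any parity of $x+y$ can be found by exchanging two bits. Algorithms that read their input through parity queries therefore give protocols for $f\circ\oplus$.

A central question about XOR functions is whether all efficient protocols are essentially of this form. For deterministic protocols and total functions the answer is yes. Montanaro and Osborne~\cite{MO10} showed that the one-way complexity equals the number of non-adaptive parity queries needed. Hatami, Hosseini and Lovett~\cite{HHL18} showed that the two-way complexity is polynomially related to parity decision tree depth.

\paragraph{The linear sketching conjecture.}
The randomized form of a non-adaptive parity algorithm is a linear sketch.

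\begin{Def}
A \emph{linear sketch} of dimension $D$ is a pair $(L,g)$, where $L:\F^n\to\F^D$ is linear and $g:\F^D\to\F$ is arbitrary. We write $\Rlin(f)$ for the least $D$ for which some distribution on sketches of dimension $D$ satisfies $\Pr[g(Lz)=f(z)]\ge 2/3$ for every $z$.
\end{Def}

Linear sketches are a basic tool in streaming and distributed computation, because they can be updated and added together. Their limitations are usually proved through one-way communication. Indeed \alice{} can send $Lx$, so the public-coin one-way complexity satisfies $\Rone(f\circ\oplus)\le\Rlin(f)$. Kannan, Mossel, Sanyal and Yaroslavtsev proposed that nothing substantially better is ever available to her.

\begin{Conj}[\cite{KMSY18}]\label{conj:main}
For every $f:\F^n\to\F$, the quantities $\Rone(f\circ\oplus)$ and $\Rlin(f)$ are equal up to polylogarithmic factors.
\end{Conj}

They verified the conjecture for several classes of functions and proved a version of it for uniformly distributed inputs. Hosseini, Lovett and Yaroslavtsev~\cite{HLY19} proved the analogous statement when the input is the sum of the inputs of $\Theta(n)$ players. To our knowledge the two-player conjecture has remained open, even in the weak form $\Rlin(f)\le(\Rone(f\circ\oplus)+\log n)^{O(1)}$.

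\subsection{Our approach, ideas, and results}

\paragraph{Result 1: an exponential separation.}
Let $\Rsim$ denote public-coin communication complexity in the simultaneous model, where each player sends one message to a referee. Clearly $\Rone\le\Rsim$.

\begin{Thm}\label{thm:log}
For every $\epsilon>0$ there are explicit total functions $f:\F^n\to\F$, for infinitely many $n$, with
\[
\Rsim(f\circ\oplus)=O_\epsilon(\log n)\qquad\text{and}\qquad \Rlin(f)\ge n^{1/2-\epsilon}.
\]
In particular, Conjecture~\ref{conj:main} is false, and so is its weak form.
\end{Thm}

The construction has features in common with the degree-reduction method of Tsang, Wong, Xie and Zhang~\cite{TWXZ13}. They write a polynomial as $t_1p_1+\dots+t_cp_c+p_0$, with linear $t_j$ and with $p_j$ of lower degree, and call the least such $c$ its polynomial rank. Once the $t_j$ have been queried, what remains has lower degree. To bound the rank, they pass to subspaces on which a derivative is constant. Similar notions appear here, but serve to design a function rather than to analyze a given one.

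Take a cubic polynomial
\[
P_t(w)=p_0(w)+t_1p_1(w)+\dots+t_cp_c(w),
\]
where the $p_j$ are quadratic forms in a long vector $w$. After $t$ is queried, $P_t$ is quadratic. The directions $w$ for which the derivative $\Delta_wP_t$ is constant form a subspace, and on this subspace the degree drops again: $P_t$ is linear there. So the value of the constant is a single parity of $w$. \emph{Which} parity it is depends on $t$, and a sketch must be chosen before $t$ is known.

The two players need not wait for $t$. If they hold $x$ and $y$ with $x+y=w$, then
\[
P_t(x)+P_t(y)=\Delta_wP_t(y),
\]
and the right-hand side is the desired constant. The $c+1$ bits $p_0(x),\dots,p_c(x)$ determine $P_t(x)$ for all $2^c$ values of $t$ at once. Repeating this at a few random shifts also tests whether the derivative is constant, which lets us make the function total.

It remains to choose $P$ so that the $2^c$ parities cannot be packed into a small sketch. We find directions whose coordinates have degree $\ell$ in $t$, and along which the derivative is any prescribed monomial of degree at most $2\ell+1$ in $t$. A sketch sees only linear combinations of the coordinates, and these have degree $\ell$. Counting dimensions then shows that it needs exponentially many of them.

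\paragraph{Result 2: a nearly linear lower bound.}
Composing the construction with itself widens the gap between the two degrees, at a polynomial cost in communication.

\begin{Thm}\label{thm:polylog}
For every integer $k\ge1$ and every $\epsilon>0$ there are explicit total functions $f:\F^n\to\F$, for infinitely many $n$, with
\[
\Rsim(f\circ\oplus)=O_{k,\epsilon}\big(\log^{2^k-1}n\big)\qquad\text{and}\qquad \Rlin(f)\ge n^{1-2^{-k}-\epsilon}.
\]
\end{Thm}

Thus polylogarithmic communication is compatible with sketches that are hardly shorter than the input.

\paragraph{Result 3: limits of the separation.}
Two complementary statements show that neither the size of the gap nor the number of players can be essentially increased. Both follow quickly from known techniques, and we claim no novelty for them. Let $\Rthree(f)$ be the public-coin cost of computing $f(x_1+x_2+x_3)$ when players $1$ and $2$ broadcast one message each, in this order, and player $3$ gives the answer.

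\begin{Prop}\label{prop:exp}
For every $f$ we have $\Rlin(f)\le 27\cdot 2^{\Rone(f\circ\oplus)}$.
\end{Prop}

\begin{Prop}\label{prop:three}
For every $f$ we have $\Rlin(f)=O\big((1+\Rthree(f))^4\big)$.
\end{Prop}

Together with Theorem~\ref{thm:log}, the second statement gives an exponential gap between two and three players.

\begin{Cor}
There are total functions $f$ with $\Rsim(f\circ\oplus)=O(\log n)$ and $\Rthree(f)=n^{\Omega(1)}$.
\end{Cor}

\subsection{Related work}

The closest separation we know is due to Podolskii and Sluch~\cite{PS24}. They used covering codes to separate one-way communication from non-adaptive parity queries for \emph{partial} functions, with both measures \emph{deterministic}. Our functions are total, and our lower bound holds against randomized sketches.

Li, Nguyen and Woodruff~\cite{LNW14} showed that turnstile streaming algorithms that handle very long streams can be converted into linear sketches, and \cite{HLY19} treats modular updates. Kallaugher and Price~\cite{KP20} separated streaming algorithms from sketches when the length of the stream or its intermediate states are restricted. Their problems are not two-player XOR problems.

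The paper \cite{TWXZ13} concerns deterministic two-way protocols and the Log-rank conjecture; see Zhang~\cite{Zha26} for recent progress on its bounds. It does not consider sketches or one-way protocols.

Our dimension count is in the style of Smolensky~\cite{Smo87}, and Lemma~\ref{lem:restrict} is the binary case of an inequality of Nie and Wang~\cite{NW15}. Lemma~\ref{lem:cycle} is an instance of a classical feature of characteristic two: a quadratic form in an odd number of variables can be nonzero on its radical, and its value there is measured by the half-discriminant (see~\cite{Knu91}). Our use of it was suggested by parity proofs of quantum contextuality such as Mermin's~\cite{Mer90}.

\section{Preliminaries and notation}

Logarithms are to base $2$. Polynomials are over $\F$ and are identified with the functions they define. For $S\subseteq[c]$ and $t\in\F^c$ we write $t^S=\prod_{j\in S}t_j$. The polynomials of degree at most $m$ on $\F^c$ form a space with basis $\{t^S:|S|\le m\}$ and dimension
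\[
B(c,m)=\sum_{i\le m}\binom ci .
\]

\paragraph{Complexity measures.}
All protocols use public coins and err with probability at most $1/3$ on each input. Messages have fixed lengths, and the cost is the total number of bits sent. The final answer is not counted.

\paragraph{Derivatives.}
The derivative of $g:\F^N\to\F$ in direction $w$ is $\Delta_wg(v)=g(v+w)+g(v)$. We write $\Delta_wg\equiv a$ if it takes the value $a$ at every $v$. If $g$ has degree at most $d\ge1$, then $\Delta_wg$ has degree at most $d-1$. Since $\Delta_{w+w'}g(v)=\Delta_wg(v+w')+\Delta_{w'}g(v)$, constant derivatives add.

\begin{Fact}\label{fact:add}
If $\Delta_wg\equiv a$ and $\Delta_{w'}g\equiv a'$, then $\Delta_{w+w'}g\equiv a+a'$.
\end{Fact}

\paragraph{Low-degree polynomials.}
We use the minimum distance of Reed--Muller codes.

\begin{Fact}\label{fact:RM}
A nonzero polynomial of degree at most $d$ equals $1$ on at least a $2^{-d}$ fraction of all points.
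\end{Fact}

We also need to know that a dense set retains its share of the dimension. A proof is given in Appendix~\ref{app:restrict}.

\begin{Lem}[\cite{NW15}]\label{lem:restrict}
Let $\mathcal T\subseteq\F^c$ have density $\rho$. The restrictions to $\mathcal T$ of the polynomials of degree at most $m$ form a space of dimension at least $\rho\,B(c,m)$.
\end{Lem}

\section{Constant derivatives and the main protocol}

Each of our functions is attached to a family $P=(P_t)_{t\in\F^c}$ of polynomials $P_t:\F^N\to\F$.

\begin{Def}
The function $f_P:\F^c\times\F^N\to\F$ is given by
\[
f_P(t,w)=1\quad\Longleftrightarrow\quad \Delta_wP_t\equiv1 .
\]
\end{Def}

This is a total function of $n=c+N$ bits. We isolate one property of $P$ that makes $f_P$ easy for protocols, and another that makes it hard for sketches.

\subsection{The main protocol}

\begin{Def}
Let $d\ge1$. The family $P$ has \emph{type} $(s,d)$ if there are functions $\alpha_1,\dots,\alpha_s:\F^c\to\F$ and polynomials $p_1,\dots,p_s:\F^N\to\F$ of degree at most $d$ such that $P_t=\sum_{j=1}^s\alpha_j(t)\,p_j$ for all $t$.
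\end{Def}

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
{\bf Main Protocol}\\
{\bf Input}: \alice{} holds $(t^A,x)$ and \bob{} holds $(t^B,y)$.\\
{\bf Output}: $f_P(t,w)$, where $t=t^A+t^B$ and $w=x+y$.
\begin{enumerate}
\item Draw public, independent, uniform points $v_1,\dots,v_{2^d}\in\F^N$.
\item \alice{} sends $t^A$ and the bits $p_j(x+v_i)$ for all $i,j$.
\item \bob{} sends $t^B$ and the bits $p_j(y+v_i)$ for all $i,j$.
\item The referee computes $t$ and, for each $i$, the bit
\[
b_i=\sum_{j=1}^s\alpha_j(t)\big(p_j(x+v_i)+p_j(y+v_i)\big).
\]
The answer is $1$ if and only if every $b_i$ equals $1$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{Thm}\label{thm:protocol}
If $P$ has type $(s,d)$, then $\Rsim(f_P\circ\oplus)\le 2(c+2^ds)$. The Main Protocol attains this bound and never errs when the correct answer is $1$.
\end{Thm}

\begin{proof}
Each player sends $c+2^ds$ bits. Since $x+v_i=(y+v_i)+w$, we have
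\[
b_i=P_t(x+v_i)+P_t(y+v_i)=\Delta_wP_t(y+v_i).
\]
If $f_P(t,w)=1$, then every $b_i$ is $1$. Otherwise $1+\Delta_wP_t$ is a nonzero polynomial of degree at most $d-1$. The points $y+v_i$ are independent and uniform. By Fact~\ref{fact:RM}, the probability that every $b_i$ is $1$ is at most $(1-2^{1-d})^{2^d}\le e^{-2}<1/3$.
\end{proof}

\subsection{A lower bound for sketches}

\begin{Def}
The family $P$ is \emph{$(\ell,m)$-rich} if for every $S\subseteq[c]$ with $|S|\le m$ there is a map $z_S:\F^c\to\F^N$, all of whose coordinates have degree at most $\ell$, such that
\[
\Delta_{z_S(t)}P_t\equiv t^S\qquad\text{for every }t\in\F^c .
\]
\end{Def}

\begin{Thm}\label{thm:lower}
Suppose that $P$ is $(\ell,m)$-rich. If a distribution on sketches of dimension $D$ computes $f_P$ with probability at least $1/2+\gamma$ on every input, then
\[
D\ \ge\ 2\gamma\cdot\frac{B(c,m)}{B(c,\ell)} .
\]
In particular, $\Rlin(f_P)\ge B(c,m)/(3B(c,\ell))$.
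\end{Thm}

\begin{proof}
Let $\mathcal S$ be the collection of subsets of $[c]$ of size at most $m$. Choose $t\in\F^c$ and $u\in\F^{\mathcal S}$ independently and uniformly, and put
\[
w(t,u)=\sum_{S\in\mathcal S}u_S\,z_S(t).
\]
By Fact~\ref{fact:add}, the derivative of $P_t$ in direction $w(t,u)$ is the constant $\sum_Su_St^S$. Hence
\begin{equation}\label{eq:value}
f_P\big(t,w(t,u)\big)=\langle\varphi(t),u\rangle,\qquad\text{where }\varphi(t)=(t^S)_{S\in\mathcal S}.
\end{equation}
By averaging, some fixed sketch $(L,g)$ of dimension $D$ is correct on this random input with probability at least $1/2+\gamma$.

Let $H(t)$ be the $D\times|\mathcal S|$ matrix whose column $S$ is $L(0,z_S(t))$. As $L$ is linear and does not depend on $t$, every entry of $H(t)$ is a polynomial of degree at most $\ell$ in $t$. Moreover,
\begin{equation}\label{eq:view}
L\big(t,w(t,u)\big)=L(t,0)+H(t)u .
\end{equation}
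Let $\mathcal T$ be the set of $t$ for which $\varphi(t)$ lies in the row space of $H(t)$, and let $\rho$ be its density.

We first show that $\rho\ge2\gamma$. If $t\notin\mathcal T$, there is a vector $u^*$ with $H(t)u^*=0$ and $\langle\varphi(t),u^*\rangle=1$. Replacing $u$ by $u+u^*$ preserves \eqref{eq:view} and flips \eqref{eq:value}. For such a $t$ the sketch is therefore correct for exactly half of all $u$. The overall success probability is at most $\rho+(1-\rho)/2$, which gives $\rho\ge2\gamma$.

Next, by the definition of $\mathcal T$, there are functions $\lambda_1,\dots,\lambda_D:\mathcal T\to\F$ such that
\[
t^S=\sum_{j=1}^D\lambda_j(t)\,H_{j,S}(t)\qquad\text{for all }t\in\mathcal T\text{ and }S\in\mathcal S .
\]
The $\lambda_j$ may have any degree; what matters is that they do not depend on $S$. It follows that, on $\mathcal T$, every polynomial of degree at most $m$ lies in the span of the $D\cdot B(c,\ell)$ functions
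\[
\lambda_j(t)\,t^U\qquad(j\in[D],\ |U|\le\ell).
\]
Lemma~\ref{lem:restrict} now gives $D\cdot B(c,\ell)\ge\rho\,B(c,m)\ge2\gamma\,B(c,m)$. The last assertion is the case $\gamma=1/6$.
\end{proof}

\section{Rich families of low degree}

We now construct families that have small type and are $(\ell,m)$-rich with $m$ much larger than $\ell$. The following estimate turns a gap between the degrees into a gap between the dimensions.

\begin{Lem}\label{lem:binom}
Let $\kappa\ge2$ and $\epsilon>0$, and let $b\ge\max\{2,(e\kappa)^{1/\epsilon}\}$ be an integer. Let $m\ge1$, $c=bm$, $\ell\le m/\kappa$ and $M=B(c,m)$. Then $m\le\log M$ and
\[
B(c,m)/B(c,\ell)\ \ge\ M^{1-1/\kappa-\epsilon/2}.
\]
\end{Lem}

\begin{proof}
We have $M\ge\binom cm\ge b^m\ge2^m$. Put $\theta=1/(\kappa b)<1$. Then
\[
\theta^{m/\kappa}B(c,\ell)\le\sum_{i\le\ell}\binom ci\theta^i\le e^{\theta c}=e^{m/\kappa}.
\]
Thus $B(c,\ell)\le(e\kappa b)^{m/\kappa}\le b^{(1+\epsilon)m/\kappa}\le M^{1/\kappa+\epsilon/2}$.
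\end{proof}

\subsection{Cubic polynomials}

We begin with the cubic case. It already proves Theorem~\ref{thm:log}, and its key identity is also the inductive step of the general construction.

\begin{Lem}[Odd cycle identity]\label{lem:cycle}
Let $h\ge1$ and $m=2h+1$, and read all indices modulo $m$. Given $a_1,\dots,a_m\in\F$, define
\[
Q_a(Y)=\sum_{i=1}^m a_iY_iY_{i+1}
\qquad\text{and}\qquad
Z_i=a_{i+1}a_{i+3}\cdots a_{i+2h-1}.
\]
Then $Q_a(Y+Z)=Q_a(Y)+a_1a_2\cdots a_m$ for all $Y\in\F^m$.
\end{Lem}

\begin{proof}
Expand, and collect the coefficient of each $Y_i$:
\[
Q_a(Y+Z)+Q_a(Y)=\sum_{i=1}^mY_i\,(a_iZ_{i+1}+a_{i-1}Z_{i-1})+\sum_{i=1}^ma_iZ_iZ_{i+1}.
\]
Since $i-1\equiv i+2h\pmod m$, we have
\[
a_iZ_{i+1}=a_ia_{i+2}\cdots a_{i+2h-2}\,a_{i+2h}=a_{i-1}Z_{i-1}.
\]
So the first sum vanishes. In the second sum, $Z_iZ_{i+1}=a_{i+1}a_{i+2}\cdots a_{i+2h}$, so every term equals $a_1\cdots a_m$. The number of terms is odd.
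\end{proof}

For example, the form $a_1Y_1Y_2+a_2Y_2Y_3+a_3Y_3Y_1$ has constant derivative $a_1a_2a_3$ in the direction $(a_2,a_3,a_1)$.

To treat monomials of all degrees together, we set $t_0=1$. A \emph{word} of length $m$ is a sequence $R=(r_1,\dots,r_m)$ of elements of $\{0,1,\dots,c\}$, and we write $t^R=t_{r_1}\cdots t_{r_m}$. For $S\subseteq[c]$ with $|S|\le m$, let $R(S)$ be the word of length $m$ that lists $S$ in increasing order and is then padded with zeros. Thus $t^{R(S)}=t^S$.

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Take $\kappa=2$ and fix $b$ as in Lemma~\ref{lem:binom}. For $\ell\ge1$ put $m=2\ell+1$, $c=bm$ and $M=B(c,m)$. Give each $S\subseteq[c]$ with $|S|\le m$ its own block $w^S$ of $m$ variables, and define
\[
P_t(w)=\sum_{|S|\le m}\ \sum_{i=1}^m t_{r_i(S)}\,w^S_i\,w^S_{i+1},
\]
where $r_i(S)$ is the $i$th letter of $R(S)$ and $w^S_{m+1}=w^S_1$.

Grouping the terms by their factor $t_0,\dots,t_c$ shows that $P$ has type $(c+1,2)$. By Theorem~\ref{thm:protocol}, $\Rsim(f_P\circ\oplus)\le10c+8$.

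Fix $S$ and apply Lemma~\ref{lem:cycle} with $h=\ell$ and $a_i=t_{r_i(S)}$. Let $z_S(t)$ be the resulting vector $Z$ in block $S$, and zero in all other blocks. Each of its coordinates is zero or a product of $\ell$ of the $t_j$. The shift by $z_S(t)$ affects only the summand indexed by $S$, and changes it by $t^S$. So $P$ is $(\ell,m)$-rich. Theorem~\ref{thm:lower} and Lemma~\ref{lem:binom} give
\[
\Rlin(f_P)\ge\tfrac13M^{1/2-\epsilon/2}.
\]

Finally, $n=bm+mM$ and $m\le\log M$, so $M\le n=O_\epsilon(M\log M)$. Hence $c=O_\epsilon(\log n)$, and $\Rlin(f_P)\ge n^{1/2-\epsilon}$ once $\ell$ is large.
\end{proof}

The hard inputs in Theorem~\ref{thm:lower} all have a constant derivative. On such inputs the Main Protocol works with the single shift $v=0$. So the corresponding partial function has a \emph{deterministic} simultaneous protocol of cost $O(\log n)$, and still needs randomized sketches of dimension $n^{1/2-\epsilon}$.

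\subsection{Constant-degree polynomials}

Lemma~\ref{lem:cycle} uses only that each $Y_i$ is shifted by the constant $Z_i$. We may therefore replace $Y_i$ by any polynomial that has $Z_i$ as a constant derivative. For $\ell\ge1$, let
\[
m_0=\ell,\qquad m_k=2m_{k-1}+1=2^k(\ell+1)-1,\qquad N_k=m_1m_2\cdots m_k,
\]
with $N_0=1$.

\begin{Lem}\label{lem:tower}
For every $k\ge0$ and every word $R$ of length $m_k$, there are a polynomial $G_R(t,w)$ on $\F^c\times\F^{N_k}$ and a map $z_R:\F^c\to\F^{N_k}$ with the following properties.
\begin{enumerate}
\item $G_R$ has degree at most $2^k-1$ in $t$ and degree at most $2^k$ in $w$.
\item Every coordinate of $z_R$ has degree at most $\ell$.
\item $G_R(t,w+z_R(t))=G_R(t,w)+t^R$ for all $t$ and $w$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use induction on $k$. For $k=0$, take $G_R(t,w)=w$ and $z_R(t)=t^R$.

Let $k\ge1$, and put $h=m_{k-1}$ and $m=m_k=2h+1$. Write $R=(r_1,\dots,r_m)$, with indices modulo $m$. For each $i$ consider the word
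\[
R_i=(r_{i+1},r_{i+3},\dots,r_{i+2h-1})
\]
of length $h$. Split $w$ into $m$ blocks $w^1,\dots,w^m$ of $N_{k-1}$ variables each, and define
\[
G_R(t,w)=\sum_{i=1}^m t_{r_i}\,G_{R_i}(t,w^i)\,G_{R_{i+1}}(t,w^{i+1}),
\qquad
z_R(t)=\big(z_{R_1}(t),\dots,z_{R_m}(t)\big).
\]
The degree in $t$ is at most $1+2(2^{k-1}-1)=2^k-1$, and the degree in $w$ is at most $2^k$. The second property is inherited from the $z_{R_i}$.

For the third, put $a_i=t_{r_i}$ and $Y_i=G_{R_i}(t,w^i)$, so that $G_R(t,w)=Q_a(Y)$. By induction, adding $z_R(t)$ to $w$ adds $t^{R_i}=Z_i$ to each $Y_i$. By Lemma~\ref{lem:cycle}, this adds $a_1\cdots a_m=t^R$ to $Q_a(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
Take $\kappa=2^k$ and fix $b$ as in Lemma~\ref{lem:binom}. For $\ell\ge1$ put $m=m_k$, $c=bm$ and $M=B(c,m)$. Note that $\ell\le m/\kappa$. Give each $S\subseteq[c]$ with $|S|\le m$ its own block $w^S$ of $N_k$ variables, and let
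\[
P_t(w)=\sum_{|S|\le m}G_{R(S)}(t,w^S).
\]

Expanding in the monomials of $t$ shows that $P$ has type $(B(c,\kappa-1),\kappa)$. By Theorem~\ref{thm:protocol}, $\Rsim(f_P\circ\oplus)=O_k(c^{\kappa-1})$.

Placing $z_{R(S)}(t)$ in block $S$ and zero elsewhere shows that $P$ is $(\ell,m)$-rich. Theorem~\ref{thm:lower} and Lemma~\ref{lem:binom} give $\Rlin(f_P)\ge\frac13M^{1-1/\kappa-\epsilon/2}$.

Since $N_k\le m^k$ and $m\le\log M$, the input length $n=c+N_kM$ satisfies $M\le n=O_{k,\epsilon}(M\log^kM)$, and $c=O_{k,\epsilon}(\log n)$. Both claims follow for all large $\ell$.
\end{proof}

\section{Limits of the separation}

In this section we use Fourier analysis on $\F^n$, with $\chi_\alpha(z)=(-1)^{\langle\alpha,z\rangle}$ and $\hat h(\alpha)=\av_z[h(z)\chi_\alpha(z)]$.

\subsection{Two players}

The following is the standard sampling argument for functions of small spectral norm; compare~\cite{Gro97,KMSY18}.

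\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Take a one-way protocol of cost $s$ and fix its coins $\omega$. Let $A_\mu$ be the set of inputs on which \alice{} sends $\mu$. Let $g_\mu(y)\in\{\pm1\}$ be $(-1)$ raised to \bob's answer when he holds $y$ and receives $\mu$. Put
\[
h_\omega(z)=\sum_\mu\av_x\big[1_{A_\mu}(x)\,g_\mu(x+z)\big].
\]
By Cauchy--Schwarz and Parseval,
\[
\|\widehat{h_\omega}\|_1\le\sum_\mu\|1_{A_\mu}\|_2\,\|g_\mu\|_2=\sum_\mu\big(|A_\mu|/2^n\big)^{1/2}\le2^{s/2}.
\]
So $h=\av_\omega[h_\omega]$ has $\|\hat h\|_1\le2^{s/2}$. The correctness of the protocol gives $(-1)^{f(z)}h(z)\ge1/3$ for all $z$.

Draw $\alpha$ with probability $|\hat h(\alpha)|/\|\hat h\|_1$. Then $\|\hat h\|_1\,\mathrm{sgn}(\hat h(\alpha))\,\chi_\alpha(z)$ is determined by one parity of $z$, and it has mean $h(z)$ and variance at most $2^s$. By Chebyshev's inequality, the average of $27\cdot2^s$ independent copies has the sign of $h(z)$ with probability at least $2/3$.
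\end{proof}

\subsection{Three players}

We follow the scheme of \cite{HLY19}, with almost-periodicity as the analytic input. The version below, which builds on Croot and Sisask~\cite{CS10} and Sanders~\cite{San12}, is due to Schoen and Sisask.

\begin{Thm}[\cite{SS16}]\label{thm:AP}
Let $r\ge1$, let $A_1,A_2\subseteq\F^n$ have density at least $2^{-r}$, and let $W\subseteq\F^n$ be arbitrary. Put $h(z)=\Pr[z+a_1+a_2\in W]$, where $a_1\in A_1$ and $a_2\in A_2$ are independent and uniform. Then there is a subspace $V$ of co-dimension $O(r^4)$ such that $|h(z+v)-h(z)|\le1/10$ for all $z\in\F^n$ and $v\in V$.
\end{Thm}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
By repetition, there is a protocol with error at most $1/100$ and cost $s=O(1+\Rthree(f))$. By the minimax theorem, it suffices to find, for each distribution $\nu$ on $\F^n$, one sketch of dimension $O((s+1)^4)$ that errs with probability at most $1/3$ under $\nu$.

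Draw $z\sim\nu$, draw $x_1$ and $x_2$ independently and uniformly, and set $x_3=z+x_1+x_2$. Fix the coins so that the error on this input is at most $1/100$. The two messages partition the pairs $(x_1,x_2)$ into at most $2^s$ product sets. Those of density less than $2^{-s}/100$ have total density at most $1/100$. Hence there is a part $A_1\times A_2$ of density at least $2^{-s}/100$ on which the conditional error is at most $1/99$.

Let $W$ be the set of $x_3$ on which player $3$ answers $1$ after seeing these messages, and define $h$ as in Theorem~\ref{thm:AP}. Since $z$ is independent of $(x_1,x_2)$, the conditional error equals $\av_{z\sim\nu}|h(z)-f(z)|$, where $f(z)$ is read as a real number.

Take $V$ from Theorem~\ref{thm:AP} with $r=s+7$. The sketch records the coset $z+V$, and answers $1$ if $h\ge1/2$ at a fixed representative of that coset. It can err only if $|h(z)-f(z)|\ge2/5$. By Markov's inequality, this has probability less than $1/3$.
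\end{proof}

\section{Concluding remarks}

The functions of Theorem~\ref{thm:log} are easy for parity queries as soon as two rounds are allowed. After querying $t$, write $\Delta_wP_t(v)=P_t(w)+\beta_t(w,v)$ with $\beta_t$ bilinear. Two random parities test whether $\beta_t(w,\cdot)=0$. One more parity evaluates $P_t$, which is linear on the subspace of such $w$. What our protocol shows is that nonlinear messages can substitute for this round of adaptivity. It does not separate randomized two-way communication from randomized parity decision trees.

Three questions remain. First, Lemma~\ref{lem:cycle} relies on characteristic two. Is there a similar separation for $f(x+y)$ over $\mathbb F_p$ with $p$ odd? Second, can the $O(\log n)$ communication of Theorem~\ref{thm:log} and the lower bound $n^{1-\epsilon}$ of Theorem~\ref{thm:polylog} be achieved by the same function? Third, can the exponent $4$ in Proposition~\ref{prop:three} be lowered to $1+o(1)$? That would show that Conjecture~\ref{conj:main} becomes essentially true after adding a single player.

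\appendix
\section{Polynomials on a dense set: Proof of Lemma~\ref{lem:restrict}}\label{app:restrict}

Let $J\subseteq\F^c$ be the set of points of Hamming weight at most $m$, so that $|J|=B(c,m)$. The monomial $t^S$ equals $1$ at the indicator vector of $U$ exactly when $S\subseteq U$. If the sets of size at most $m$ are ordered by size, the resulting evaluation matrix is triangular with ones on the diagonal. Hence every function on $J$ is the restriction of a polynomial of degree at most $m$. Translation preserves degree, so the same is true of every translate $J+a$, and of every subset of such a translate.

For uniform $a$, the expected size of $\mathcal T\cap(J+a)$ is $\rho|J|$. Choose $a$ for which the size is at least this. The restrictions to $\mathcal T$ of the polynomials of degree at most $m$ map onto the space of all functions on $\mathcal T\cap(J+a)$. They therefore form a space of dimension at least $\rho\,B(c,m)$. \qed

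\end{document}
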